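\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\Ex}{\mathcal E}
\newcommand{\Ha}{\mathcal H}
\newcommand{\p}{\partial}
\newcommand{\wk}{\rightharpoonup}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Singular lines in the Oseen--Frank theory]{Singular lines and non-existence of defect-free minimizers for nematic liquid crystals with unequal splay and twist constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Oseen--Frank energy is the uniaxial limit of the Landau--de Gennes energy. We study its minimization among smooth director fields in three dimensions. First, for all positive Frank constants, we prove that the limits of minimizing sequences, which are the minimizers of the relaxed energy, are smooth outside a closed set of finite length. Secondly, when the splay and twist constants differ, we prove a regularity theorem near lines of concentration. Thirdly, we show that such lines do occur. In every smooth bounded domain, including the ball, there is an open set of topologically trivial boundary data for which no defect-free minimizer exists, every minimizing sequence concentrates on a straight interior segment, and every relaxed minimizer is discontinuous.
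\end{abstract}

\maketitle

\section{Introduction}

A nematic liquid crystal is described by a symmetric traceless tensor $Q$ in the Landau--de Gennes theory, and by a unit vector field $u$ in the Oseen--Frank theory. On uniaxial tensors $Q=s_+(u\otimes u-\frac13I)$, the Landau--de Gennes elastic density with constants $L_1,\dots,L_4$ becomes
\begin{align*}
W(u,\nabla u)={}&\frac{k_1}2(\dv u)^2+\frac{k_2}2(u\cdot\curl u)^2+\frac{k_3}2|u\times\curl u|^2\\
&+\frac{k_2+k_4}2\big(\tr(\nabla u)^2-(\dv u)^2\big).
\end{align*}
Here $k_1,k_2,k_3>0$ are the splay, twist and bend constants, and $k_1-k_2=s_+^2(L_2+L_3)$. Splay and twist differ in experiments. For p-azoxyanisole, $k_1:k_2:k_3$ is about $5:3.8:10.1$; see \cite{FH}.

The integral of the last term of $W$ depends only on the boundary values, which we prescribe. We may therefore take $k_2+k_4=k:=\min\{k_1,k_2\}$. Then
\begin{equation}\label{W}
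W=\frac k2|\nabla u|^2+\frac{k_3-k}2|(u\cdot\nabla)u|^2+\frac{k_1-k}2(\dv u)^2+\frac{k_2-k}2(u\cdot\curl u)^2,
\end{equation}
which is comparable to $|\nabla u|^2$. We write $E(u;U)=\int_UW(u,\nabla u)\,dx$.

Majumdar and Zarnescu \cite{MZ} proved that, with one elastic constant, Landau--de Gennes minimizers converge to minimizers of $E$. Contreras and Lamy \cite{CL} allowed $L_2,L_3\ne0$. Feng and Hong \cite{FH} treated $L_4\neq0$ by means of a coercive quartic density, and also studied non-minimizing solutions. In these works uniform convergence is considered only away from the singular set of the limit. For minimizers of $E$ this set has zero length, by Hardt, Kinderlehrer and Lin \cite{HKL}. It need not be empty, even when the boundary datum has a smooth extension \cite{HL}.

The natural way to look for an equilibrium without defects is to minimize among smooth fields. Let $\Omega\subset\R^3$ be a smooth bounded domain, let $g\in C^\infty(\p\Omega;S^2)$, and suppose that
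\[
\A_g:=\{u\in C^\infty(\overline\Omega;S^2):u=g\text{ on }\p\Omega\}
\]
is not empty. Let $(u_j)$ be a minimizing sequence for $E$ in $\A_g$. Along a subsequence,
\begin{equation}\label{limit}
u_j\wk u\ \text{ in }H^1(\Omega),\qquad W(u_j,\nabla u_j)\,dx\wk\mu=W(u,\nabla u)\,dx+\nu\ \text{ in }\Omega,
\end{equation}
with a measure $\nu\ge0$. We call $(u,\nu)$ a \emph{minimizing limit}. The maps $u$ obtained in this way are exactly the minimizers of the relaxation of $E$ from $\A_g$. The basic question is whether $u$ is smooth and $\nu=0$.

For the Dirichlet energy this approach is due to Bethuel, Brezis and Coron \cite{BBC} and to Giaquinta, Modica and Sou\v cek \cite{GMS1}. The latter authors proved partial regularity, using the monotonicity formula; see also \cite{BB}, and \cite{Ri} for a recent account of the problem. Singular relaxed minimizers have been found when the competitors are required to be axially symmetric. In such classes Hardt, Lin and Poon \cite{HLP} obtained point singularities, and Martinazzi \cite{Ma} obtained a line; see also \cite{DWW}.

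For general Frank constants, Giaquinta, Modica and Sou\v cek \cite{GMS2} computed the relaxed energy. It allows singular lines with tension
\begin{equation}\label{Gamma}
\Gamma=4\pi\int_0^1\sqrt{kk_3+k(k-k_3)s^2}\,ds .
\end{equation}
Hong \cite{Ho} studied partial regularity for modified relaxed functionals. To our knowledge, it was not known whether singular lines ever appear in a relaxed minimizer when no symmetry is imposed. Our main result, Theorem \ref{T3}, is that they appear whenever $k_1\ne k_2$.

We begin with partial regularity. No monotonicity formula is used.

\begin{theorem}\label{T1}
Let $k_1,k_2,k_3>0$ and let $(u,\nu)$ be a minimizing limit. There is a relatively closed set $\Sigma\subset\Omega$ with $\Ha^1(\Sigma)<\infty$ such that $u$ is smooth in $\Omega\setminus\Sigma$ and $\nu(\Omega\setminus\Sigma)=0$. Moreover, $u$ is a weak solution of the Oseen--Frank system in $\Omega$.
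\end{theorem}

Next, we describe the limit near a line. Let
\[
D(u)=(u\cdot\p_2u\times\p_3u,\ u\cdot\p_3u\times\p_1u,\ u\cdot\p_1u\times\p_2u).
\]
For $e,y\in S^2$ put
\[
M(y)=kk_3I+k(k-k_3)\,y\otimes y,\qquad G_e=(e\cdot Me)^{1/2},\qquad \xi_e=Me/G_e .
\]
The density
\[
X_e(u):=W(u,\nabla u)-\xi_e(u)\cdot D(u)
\]
is non-negative, and it differs from $W$ by a null Lagrangian. For $b\in S^2$ define the \emph{excess}
\[
\Ex(u;B_r(x),e,b)=\frac1r\int_{B_r(x)}X_e(u)+\frac1{r^3}\int_{B_r(x)}|u-b|^2 .
\]

\begin{theorem}\label{T2}
Let $k_1\ne k_2$. For every $\alpha>0$ there is $\delta_2>0$ with the following property. Let $(u_j)$ be as in \eqref{limit}, let $B_r(x_0)\Subset\Omega$ and $0<\delta\le\delta_2$, and let $e,b\in S^2$ satisfy $|b+e|\ge\alpha$. Assume that for all large $j$
\[
E(u_j;B_r(x_0))\le3\Gamma r,\qquad \Ex(u_j;B_r(x_0),e,b)\le\delta .
\]
Then, in $B_{r/8}(x_0)$, the map $u$ is smooth, $|u-b|\le C\sqrt\delta$, and $\nu=\Gamma\,\Ha^1\llcorner\Sigma$. Near each of its points in this ball, $\Sigma$ coincides with a straight line.
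\end{theorem}

Let $\Omega_\sigma=\{x\in\Omega:\dist(x,\p\Omega)>\sigma\}$. By a \emph{chord} we mean an open segment in $\Omega$ which meets $\p\Omega$ transversally at both ends. Every smooth bounded domain has chords.

\begin{theorem}\label{T3}
Let $k_1,k_2,k_3>0$ with $k_1\ne k_2$. Let $I$ be a chord of $\Omega$, and let $\sigma>0$ be sufficiently small. There is a non-empty set $\mathcal U\subset C^\infty(\p\Omega;S^2)$, open in the $C^1$ topology, such that for every $g\in\mathcal U$ the class $\A_g$ is not empty and the following hold.
\begin{enumerate}
\item[(i)] The energy $E$ has no minimizer in $\A_g$, nor among the extensions of $g$ in $H^1\cap C(\overline\Omega;S^2)$.
\item[(ii)] For every minimizing limit $(u,\nu)$, the map $u$ is smooth in $\Omega_\sigma$ and
\[
\nu\llcorner\Omega_\sigma=\Gamma\,\Ha^1\llcorner S .
\]
Here $S$ is a straight segment crossing $\Omega_\sigma$, at Hausdorff distance less than $\sigma$ from $I\cap\Omega_\sigma$.
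\item[(iii)] No minimizer of the relaxed energy is continuous on $\overline\Omega$.
\end{enumerate}
\end{theorem}

Thus the regularity question has a negative answer for every pair $k_1\ne k_2$, however close, and the failure is stable under perturbation of the boundary datum. The proof has three steps.

Step I. A cross-section of a line with direction $e$ covers $S^2$ once and costs at least $\Gamma$. When $k_1\neq k_2$, the optimal cross-section is unique up to translation and dilation, and it tends to $-e$ at infinity. If the surrounding director is $b\ne-e$, a cross-section with core radius $\lambda$ must turn from $-e$ to $b$, at a cost of order $1/|\log\lambda|$. So small excess forces a core that is thinner than any power of the excess.

Step II. Such a core can be cut out of the boundary of a cylinder at negligible cost. We compare with the solution of a linear system, into which a straight line is inserted. This shows that the excess decays from one scale to the next.

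Step III. The decay is geometric, so the inequality $b\ne-e$ persists at all scales. Hence the limit $u$ stays close to $b$, and the whole core passes into $\nu$.

The inequality $X_e\ge0$ and the optimal profiles go back to \cite{GMS2}. The insertion of a line is the dipole construction of \cite{BCL,GMS2}. Proving decay by comparison with a linear problem follows \cite{HKL,Lu}. What we add is the rigidity and thinness in Step I, and a decay estimate which holds in the presence of a line.

\begin{remark}
On a ball every continuous uniaxial tensor field has a continuous director. So if $L_2+L_3\ne0$ and the Frank constants are positive, the limiting $Q$-tensor functional of \cite{FH} has, for the data of Theorem \ref{T3}, no minimizer among continuous uniaxial tensors. Part (ii) also applies to the minimizers of $E+\varepsilon\int|\nabla u|^4$ as $\varepsilon\to0$, since after smoothing they form a minimizing sequence in $\A_g$.
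\end{remark}

\begin{remark}
Theorem \ref{T3} concerns minimizers. We do not exclude smooth equilibria of higher energy with the same boundary values. Theorems \ref{T2} and \ref{T3} say nothing about the case $k_1=k_2$.
\end{remark}

Section 2 contains the planar estimates, and Section 3 the decay of the excess. Theorems \ref{T1} and \ref{T2} are proved in Section 4, and Theorem \ref{T3} in Section 5.

\section{The line tension and planar maps}

Unless indicated otherwise, $c$ and $C$ depend only on the Frank constants. We write $x=(x',z)$, denote planar discs by $B'_r$, and put $\pi(y)=y/|y|$. All quantities above are covariant under simultaneous rotations of the domain and the target.

Every two-form on $S^2$ is closed. So for a continuous map $u$ of class $H^1$,
\begin{equation}\label{div}
\dv\big(h(u)D(u)\big)=0\qquad\text{for all }h\in C^\infty(S^2).
\end{equation}
Testing with the coordinate functions, we see that $\int\xi_e(u)\cdot D(u)$ is unchanged by compactly supported continuous modifications of $u$. It is also constant on $\A_g$.

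\begin{lemma}\label{L21}
The density $X_e$ is a non-negative quadratic form in $\nabla u$, and
\begin{equation}\label{Xb}
c|\p_eu|^2\le X_e\le C|\nabla u|^2,\qquad X_{e'}\le CX_e+C|e-e'|^2|\nabla u|^2 .
\end{equation}
Moreover $\int_{S^2}G_e\,dA=\Gamma$ and $\int_{S^2}\xi_e\,dA=\Gamma e$.
\end{lemma}

\begin{proof}
Fix $y\in S^2$, and identify $T_yS^2$ with $\mathbb C$ so that multiplication by $i$ is $y\times\cdot$. A gradient is then a vector $p\in\mathbb C^3$, and $D=\operatorname{Re}p\times\operatorname{Im}p$. Put $a=kI+(k_3-k)y\otimes y$ and $q=a^{1/2}p$. The first two terms of \eqref{W} add up to $\frac12|q|^2$. Since $M=(\det a)a^{-1}$, we have $\operatorname{Re}q\times\operatorname{Im}q=M^{1/2}D$.

Let $q_1,q_2,q_3$ be the components of $q$ in a positive orthonormal basis whose third vector is $M^{1/2}e/G_e$. Then $\xi_e\cdot D=\operatorname{Im}(\bar q_1q_2)$ and $q_3=(\det a)^{1/2}G_e^{-1}\,p\cdot e$. Therefore
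\begin{equation}\label{squares}
X_e=\frac12|q_1+iq_2|^2+\frac{\det a}{2G_e^2}|\p_eu|^2+\frac{k_1-k}2(\dv u)^2+\frac{k_2-k}2(u\cdot\curl u)^2 .
\end{equation}
Locally the basis depends smoothly on $e$, and \eqref{Xb} follows. The first integral is \eqref{Gamma}. The second is parallel to $e$ by symmetry, and $\xi_e\cdot e=G_e$.
\end{proof}

We regard a planar map $m$ as a map on $\R^3$ independent of $z$. We write $w(m)=W(m,\nabla m)$, $J(m)=D_3(m)$, $X(m)=X_{e_3}(m)$ and $G=G_{e_3}$. Thus
\begin{equation}\label{wX}
w(m)=X(m)+G(m)J(m).
\end{equation}
If $m=u(\cdot,z)$ is a slice, then $J(m)=D_3(u)$, and $X(m)\le CX_{e_3}(u)$ by Lemma \ref{L21}.

\begin{lemma}\label{L22}
There is a small $\eta_0>0$ such that the following hold.
\begin{enumerate}
\item[(a)] Let $\gamma$ map a circle of radius $\rho$ into $S^2$, with $s^2:=\rho\int|\gamma'|^2\le\eta_0$. Then $\gamma$ has an extension to the disc with Dirichlet integral at most $Cs^2$, which is Lipschitz if $\gamma$ is. If a domain is bounded by one or two circles on which $m\in H^1$ has such traces, then $\int G(m)J(m)$ is within $C\sum s^2$ of $\Gamma\mathbb Z$.
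\item[(b)] Let $m:U\to S^2$ be Lipschitz with $\int_U|\nabla m|^2\le\eta_0$. For $b\in S^2$ and $\chi\in C_c^1(U)$,
\[
\int\chi^2|\nabla m|^2\le C\int\chi^2X(m)+C\int|\nabla\chi|^2|m-b|^2 .
\]
\item[(c)] Let $m_l\wk m$ in $H^1(U;S^2)$. Along a subsequence there are finitely many points $a_i$ and integers $d_i$ such that, for all $h\in C^\infty(S^2)$,
\[
h(m_l)J(m_l)\wk h(m)J(m)+\Big(\int_{S^2}h\Big)\sum_id_i\delta_{a_i}.
\]
If $\int X(m_l)\to0$, then $X(m)=0$, $d_i\ge0$ and $w(m_l)\wk w(m)+\Gamma\sum_id_i\delta_{a_i}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The oscillation of $\gamma$ is at most $Cs$. Interpolate linearly along radii between $\gamma$ and its mean, and apply $\pi$. Filling each boundary circle in this way gives a map of a sphere, for which the integral of $GJ$ is $\Gamma$ times the degree.

(b) By the area formula, $m(U)$ omits a subset $Y$ of the hemisphere $\{y\cdot b<0\}$ of area at least one. For $y$ in this hemisphere there is a one-form $\beta_y$ on $S^2\setminus\{y\}$ with
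\[
d\beta_y=G\,dA,\qquad |\beta_y(y')|\le C\frac{|y'-b|}{|y'-y|}.
\]
Indeed, take $*d\varphi$ with $\Delta\varphi=G-\Gamma\delta_y$, and subtract the differential of a linear function so that the result vanishes at $b$. For $y\in Y$ we have $\int\chi^2G(m)J(m)=-\int d(\chi^2)\wedge m^*\beta_y$. Averaging over $Y$ bounds this by $C\int|\chi||\nabla\chi||m-b||\nabla m|$. Now use \eqref{wX} and Young's inequality.

(c) For $h=1$ this is the concentration theorem for Jacobians of maps into $S^2$; see \cite[Appendix E]{BCL} and \cite{GMS1}. If $\int h=0$, then $h\,dA$ is exact and $h(m_l)J(m_l)$ passes to the weak limit. The last assertion follows from \eqref{wX} and lower semicontinuity.
\end{proof}

The hypothesis $k_1\ne k_2$ enters through the next lemma.

\begin{lemma}\label{L23}
Let $k_1\ne k_2$. There is a diffeomorphism $\omega:\R^2\to S^2\setminus\{-e_3\}$ with $X(\omega)=0$, $J(\omega)>0$ and $\int w(\omega)=\Gamma$, which tends to $-e_3$ at infinity. Every non-constant $m\in H^1_{\rm loc}(\R^2;S^2)$ with $X(m)=0$ has the form $m(x')=\omega(tx'+a)$, where $t\in\R\setminus\{0\}$ and $a\in\R^2$.
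\end{lemma}

\begin{proof}
Use polar coordinates $(\rho,\phi)$, and put $N(\Theta)=(\cos^2\Theta+\frac{k_3}k\sin^2\Theta)^{1/2}$. Define
\begin{align*}
\omega&=\sin\Theta\,e_\phi+\cos\Theta\,e_3,&\rho\,\Theta'&=N\sin\Theta&&\text{if }k_1>k_2,\\
\omega&=\sin\Theta\,e_\rho+\cos\Theta\,e_3,&\rho\,\Theta'&=N^{-1}\sin\Theta&&\text{if }k_1<k_2,
\end{align*}
where $\Theta(\rho)$ increases from $0$ to $\pi$. At $0$ the function $\Theta$ is smooth and odd with $\Theta'(0)>0$, and $\pi-\Theta=O(1/\rho)$ at infinity. We have $G(\omega)=kN$ and $J(\omega)=\Theta'\sin\Theta/\rho$. In the first case
\[
\dv\omega=0,\quad w=\frac k2\Big(\Theta'^2+N^2\frac{\sin^2\Theta}{\rho^2}\Big),\quad\omega\cdot\curl\omega=\frac{\sin\Theta}\rho(N+\cos\Theta)>0 .
\]
In the second case
\[
\omega\cdot\curl\omega=0,\quad w=\frac k2\Big(N^2\Theta'^2+\frac{\sin^2\Theta}{\rho^2}\Big),\quad\dv\omega=\frac{\sin\Theta}\rho\Big(1+\frac{\cos\Theta}N\Big)>0 .
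\]
In both cases $w=GJ$. So $X(\omega)=0$ and $\int w(\omega)=\Gamma$.

Fix $y\neq-e_3$, and let $p_0$ be the gradient of $\omega$ at $\omega^{-1}(y)$. The first two terms of \eqref{squares} vanish exactly on a complex line, which must be $\mathbb Cp_0$. Multiplication by $i$ exchanges the splay and the twist, up to sign. By the strict inequalities above, $X$ is positive at $ip_0$. Hence the zero set of $X$ at $y$ is the real line $\R p_0$.

Now let $X(m)=0$. Then $|\nabla m|^2\le CG(m)J(m)$. On small discs Lemma \ref{L22}(a) gives $\int_{B'_\rho}|\nabla m|^2\le C\rho\int_{\p B'_\rho}|\nabla m|^2$, so $m$ is continuous by Morrey's lemma. On a component of $\{m\ne-e_3\}$, the gradient of $\omega^{-1}\circ m$ is a scalar function times the identity matrix. That function must be constant, so $\omega^{-1}\circ m=tx'+a$ there. This expression is bounded on bounded sets. Hence the component has no boundary point, and it is $\R^2$.
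\end{proof}

We may cut $\omega$ off to $-e_3$ far from the origin. On a further annulus with ratio of radii $R$, we may follow a path from $-e_3$ to any $b\in S^2$, parametrized linearly in $\log\rho$. This costs $O(1/\log R)$. After a dilation we obtain, for every $\eta>0$, a smooth map $\omega_{\eta,b}:\R^2\to S^2$ of degree one with
\begin{equation}\label{trunc}
\omega_{\eta,b}=b\ \text{ outside }B'_\eta,\qquad\int X(\omega_{\eta,b})\le\eta,\qquad\int w(\omega_{\eta,b})\le\Gamma+\eta .
\end{equation}
The next lemma shows that, for $b\neq-e_3$, every such map has a very thin core.

\begin{lemma}\label{L24}
Let $k_1\ne k_2$. For every $\alpha>0$ there is $\delta_0>0$ with the following property. Let $|b+e_3|\ge\alpha$ and $0<\delta\le\delta_0$, and let $m:B'_1\to S^2$ be Lipschitz with
\[
\int_{B'_1}\big(X(m)+|m-b|^2\big)\le\delta,\qquad\frac\Gamma2\le\int_{B'_1}w(m)\le\frac{3\Gamma}2,\qquad\int_{B'_1\setminus B'_{1/4}}|\nabla m|^2\le\eta_0 .
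\]
Then there are a disc $\Delta\subset B'_{1/2}$ of radius at most $2\delta^2$, and a Lipschitz map $\tilde m:B'_1\to S^2$ equal to $m$ outside $\Delta$, such that
\[
\int_{B'_{3/4}}|\nabla\tilde m|^2\le C\delta,\qquad\int_\Delta\big(J(m)-J(\tilde m)\big)=4\pi .
\]
\end{lemma}

\begin{proof}
It suffices to take sequences $m_l$, $b_l$ and $\delta_l\to0$ satisfying the hypotheses, and to prove the conclusion for large $l$ along a subsequence, with $C$ independent of the sequences. By Lemma \ref{L22}(c) and the energy bounds, $w(m_l)\wk\Gamma\delta_a$ for a single point $a$ with $|a|\le\frac14$.

Let $\lambda_l$ be the least radius of a disc with centre in $\overline{B'_{1/2}}$ carrying energy $\Gamma/2$, and let $c_l$ be the centre of such a disc. Then $\lambda_l\to0$ and $c_l\to a$. The maps $m_l(c_l+\lambda_l\,\cdot)$ have energy at most $\Gamma/2$ on unit discs, so Lemma \ref{L22}(c) produces no atoms for them. Their weak limit is therefore non-constant, and by Lemma \ref{L23} it is $\omega(t\,\cdot+a')$. This limit carries the whole energy $\Gamma$.

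By Lemma \ref{L22}(b) in the outer annulus, there is $\rho_l\in(\frac34,\frac78)$ such that $\int_{\p B'_{\rho_l}}|\nabla m_l|^2\le C\delta_l$. Put
\[
F_l(\rho)=\int_{B'_{\rho_l}\setminus B'_\rho(c_l)}|\nabla m_l|^2 .
\]
Given a small $\eta>0$, we can fix $R$ such that, for large $l$, we have $F_l(R\lambda_l)\le\eta$ and the mean of $m_l$ on $\{R\lambda_l<|x'-c_l|<2R\lambda_l\}$ is within $\eta$ of $-e_3$.

For $R\lambda_l\le\rho\le\frac18$ choose a circle about $c_l$, with radius in $(\rho,2\rho)$, on which $s^2\le C(F_l(\rho)-F_l(2\rho))$. Apply \eqref{wX} and Lemma \ref{L22}(a) between this circle and $\p B'_{\rho_l}$. The integer that appears is zero, because the energy there is small. Hence
\[
F_l(2\rho)\le C\big(F_l(\rho)-F_l(2\rho)\big)+C\delta_l .
\]
Iterating, we find $\vartheta\in(0,1)$, depending only on the Frank constants, with
\begin{equation}\label{neck}
F_l(2^iR\lambda_l)\le\vartheta^i\eta+C\delta_l .
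\end{equation}

Let $n_l$ be the number of dyadic annuli between the radii $R\lambda_l$ and $\frac18$. By Poincar\'e's inequality, the means of $m_l$ on the $i$th annulus and on the next one differ by at most $CF_l(2^iR\lambda_l)^{1/2}$. The mean on the last annulus is $b_l+o(1)$. Therefore
\[
\alpha\le C\sqrt\eta+Cn_l\sqrt{\delta_l}+o(1).
\]
Fix $\eta$ with $C\sqrt\eta\le\alpha/2$. Then $n_l\ge c\alpha\delta_l^{-1/2}$. Only $O(|\log\delta_l|)$ of these annuli have radius above $\delta_l^2$, so \eqref{neck} gives $F_l(\delta_l^2)\le C\delta_l$ for large $l$.

Choose a circle about $c_l$ with radius in $(\delta_l^2,2\delta_l^2)$ and $s^2\le C\delta_l$. Let $\Delta$ be its interior, and define $\tilde m$ in $\Delta$ by Lemma \ref{L22}(a). The maps $m_l$ and $\tilde m$ on $\Delta$ together form a map of a sphere. Its degree $d$ satisfies $\Gamma d=\int_\Delta w(m_l)+O(\delta_l)\to\Gamma$, so $d=1$.
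\end{proof}

\section{Decay of the excess}

We say that a smooth map $u:B\to S^2$ is \emph{$\tau$-minimizing} if $E(u;B)\le E(\hat u;B)+\tau$ for every continuous $\hat u\in H^1(B;S^2)$ which agrees with $u$ outside a compact subset of $B$. By \eqref{div}, the same inequality then holds with $W$ replaced by any $X_e$. Continuous maps of class $H^1$ can be approximated by smooth ones, by mollifying and applying $\pi$. So the terms of a minimizing sequence in $\A_g$ are $\tau_j$-minimizing with $\tau_j\to0$.

Let $Z_0=B'_{1/2}\times(-\frac45,\frac45)\subset B_1$.

\begin{lemma}\label{L31}
Let $u_l:B_1\to S^2$ be smooth, with $E(u_l;B_1)\le3\Gamma$, $\int_{B_1}X_{e_3}(u_l)\to0$ and $u_l\to b$ in $L^2$, where $b$ is constant. Along a subsequence there is a measure $\beta$ on $B'_{1/2}$, either zero or a unit point mass, such that in $Z_0$
\[
h(u_l)D(u_l)\wk\Big(\int_{S^2}h\Big)e_3\,\beta\otimes dz,\qquad W(u_l,\nabla u_l)\wk\Gamma\,\beta\otimes dz
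\]
for all $h\in C^\infty(S^2)$. Moreover, for $\chi\in C_c^1(B'_{1/2})$,
\begin{equation}\label{flux}
\int\chi\,h(u_l)D_3(u_l)(x',z)\,dx'\to\Big(\int_{S^2}h\Big)\int\chi\,d\beta\quad\text{uniformly for }|z|<\tfrac45 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{Xb},
\begin{equation}\label{Dprime}
|D_1|+|D_2|\le C|\p_3u||\nabla u|\le CX_{e_3}^{1/2}|\nabla u| .
\end{equation}
So $D_1(u_l),D_2(u_l)\to0$ in $L^1$. By \eqref{div}, the oscillation in $z$ of the integral in \eqref{flux} tends to zero. Choose slices $u_l(\cdot,z_l)$ which have bounded energy, tend to $b$ in $L^2$, and satisfy $\int X\to0$. Lemma \ref{L22}(c) gives \eqref{flux} with $\beta=\sum d_i\delta_{a_i}$ and $d_i\ge0$. The two weak limits follow, since $W=X_{e_3}+\xi_{e_3}\cdot D$. Finally $\frac85\Gamma\sum d_i\le3\Gamma$, so $\sum d_i\le1$.
\end{proof}

Let $Z=B'_R\times(-h,h)$ with $R,h\in(\frac14,1)$. Transport the harmonic extension from the ball to $Z$ by a bi-Lipschitz map. This gives a compact linear operator $H:H^1(\p Z)\to H^1(Z)$, and $H\varphi$ takes values in the convex hull of the values of $\varphi$. If $\varphi$ is continuous, then $H\varphi$ is continuous on $\overline Z$ and locally Lipschitz in $Z$. Since $H^1$ embeds in BMO in dimension two, the Poisson formula gives
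\begin{equation}\label{H}
\dist(H\varphi,S^2)\le C\|\nabla\varphi\|_{L^2(\p Z)}\qquad\text{if }|\varphi|=1 .
\end{equation}

\begin{lemma}\label{L32}
Let $k_1\neq k_2$. Let $u:\overline Z\to S^2$ be smooth, with Dirichlet integral at most $K$ on each flat face of $Z$. Let $P_\pm=(c_\pm,\pm h)$ and $\lambda>0$ satisfy $|c_\pm|+3\lambda<R$ and $3\lambda<h$. Suppose that $\varphi:\p Z\to S^2$ is Lipschitz, equals $u$ outside the discs $\Delta_\pm=B'_\lambda(c_\pm)\times\{\pm h\}$, and satisfies
\[
\int_{\Delta_\pm}\big(J(u)-J(\varphi)\big)\,dx'=4\pi .
\]
Let $\tilde u\in H^1\cap C(\overline Z;S^2)$ be an extension of $\varphi$ which is locally Lipschitz in $Z$. Put $e'=\pi(P_+-P_-)$. Then there is $\hat u\in H^1\cap C(\overline Z;S^2)$, equal to $u$ on $\p Z$, with
\[
\int_ZX_{e'}(\hat u)\le\int_ZX_{e'}(\tilde u)+C(1+K)\lambda+C\sum_\pm\int_{Z\cap B_{3\lambda}(P_\pm)}|\nabla\tilde u|^2 .
\]
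\end{lemma}

\begin{proof}
Let $I'$ be the part of the segment $[P_-,P_+]$ outside the balls $B_\lambda(P_\pm)$, and let $x''$ be the component of $x-P_-$ orthogonal to $e'$. The set $\tilde u(I')$ has zero area, so we may choose $y_0\notin\tilde u(I')\cup\{-e'\}$. Let $\Pi$ be the stereographic projection from $y_0$. Let $\omega'$ be the map $\omega_{\lambda,-e_3}$ of \eqref{trunc}, rotated in the domain and in the target so that $e_3$ becomes $e'$.

For small $s>0$, modify $\tilde u$ in the tube of radius $s$ around $I'$ by setting
\[
u'=\begin{cases}\omega'(x''/s^2),&|x''|\le s^2,\\[2pt]
\Pi^{-1}\big((1-t)\Pi(-e')+t\,\Pi(\tilde u)\big),&s^2<|x''|<s,\end{cases}
\qquad t=\frac{\log(|x''|/s^2)}{\log(1/s)} .
\]
The Dirichlet integral of the second region tends to zero with $s$. The first region contributes at most $C\lambda$ to $\int X_{e'}$, and it has bounded Dirichlet integral per unit length. Fix $s$ small. We can then choose radii $r_\pm\in(2\lambda,3\lambda)$ with
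\[
\int_{Z\cap\p B_{r_\pm}(P_\pm)}|\nabla u'|^2\le C+\frac C\lambda\int_{Z\cap B_{3\lambda}(P_\pm)}|\nabla\tilde u|^2 .
\]

On the boundary of the half-ball $U_\pm=Z\cap B_{r_\pm}(P_\pm)$, consider the continuous map equal to $u$ on the flat part and to $u'$ on the curved part. It differs from $\tilde u|_{\p U_\pm}$, which has degree zero, in two places. The change on $\Delta_\pm$ adds $\pm1$ to the degree, and the tube adds $\mp1$. So it has degree zero, and it has a continuous extension of class $H^1$.

Shrink this extension into an arbitrarily small homothetic copy of $U_\pm$, and fill the rest of $U_\pm$ by the $0$-homogeneous extension. The resulting Dirichlet integral is at most $C\lambda$ times that of the boundary map, up to an arbitrarily small error. Let $\hat u$ be this map in $U_\pm$, and $u'$ elsewhere.
\end{proof}

\begin{prop}\label{P}
There are $\theta\in(0,\frac1{32})$ and $C_1$ such that, for every $\alpha>0$, there is $\delta_1>0$ with the following property. Let $0<\delta\le\delta_1$, and let $u$ be smooth and $\delta^2$-minimizing in $B_1$, with $\Ex(u;B_1,e,b)\le\delta$. Assume that either
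\begin{enumerate}
\item[(a)] $E(u;B_1)\le\Gamma/2$, or
\item[(b)] $k_1\ne k_2$, $|b+e|\ge\alpha$ and $E(u;B_1)\le3\Gamma$.
\end{enumerate}
Then for every $y\in B_{1/8}$ there are $e',b'\in S^2$ with
\[
|e'-e|+|b'-b|\le C_1\sqrt\delta,\qquad\Ex(u;B_\theta(y),e',b')\le\theta\delta .
\]
Moreover, $E(u;B_\theta(y))$ is at most $\Gamma\theta/2$ in case (a), and at most $3\Gamma\theta$ in case (b).
\end{prop}

\begin{proof}
The constants $\theta$ and $C_1$ are fixed in Step 5. Take sequences $u_l$, $\delta_l\to0$, $b_l\to b$ and $y_l\to y$ satisfying the hypotheses, with $e=e_3$. It suffices to prove the conclusion for large $l$ along a subsequence.

Let $\beta$ be given by Lemma \ref{L31}, and put $\Lambda=\supp\beta\times(-\frac45,\frac45)$. In case (a) we have $\beta=0$. The bounds on $E(u_l;B_\theta(y_l))$ follow from that lemma. We say that \emph{the line is present} if $\beta=\delta_a$ with $|a|\le\frac13$. This can only happen in case (b). Put
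\[
v_l=\frac{u_l-b_l}{\sqrt{\delta_l}},\qquad m_{l,z}=u_l(\cdot,z),\qquad\delta_l(z)=\int_{B'_{1/2}}\big(X_{e_3}(u_l)+|u_l-b_l|^2\big)(x',z)\,dx' .
\]
Then $\int\delta_l(z)\,dz\le\delta_l$. Along a subsequence $v_l\wk v$ in $L^2(Z_0)$, with $\|v\|_{L^2}\le1$. Since $v_l\cdot b_l=-\frac12\sqrt{\delta_l}\,|v_l|^2$, the map $v$ takes values in $T_bS^2$.

\smallskip
\emph{Step 1. Bounds away from $\Lambda$.} By \eqref{wX} and \eqref{flux}, for each $\chi\in C_c^1(B'_{1/2})$,
\begin{equation}\label{slice}
\Big|\int\chi\,w(m_{l,z})-\Gamma\int\chi\,d\beta\Big|\le C_\chi\delta_l(z)+o(1)\quad\text{uniformly in }z .
\end{equation}
Let $F\subset B'_{1/2}\setminus\supp\beta$ be compact, and let $l$ be large. If $\delta_l(z)$ is below a small constant depending on $F$, then \eqref{slice} allows us to apply Lemma \ref{L22}(b) near $F$. Otherwise \eqref{slice} bounds the energy on $F$ by a multiple of $\delta_l(z)$ directly. In both cases
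\begin{equation}\label{off}
\int_F|\nabla m_{l,z}|^2\le C_F\,\delta_l(z).
\end{equation}
Together with \eqref{Xb}, this shows that $v_l$ is bounded in $H^1_{\rm loc}(Z_0\setminus\Lambda)$.

Let $X^0$ be the quadratic form $X_{e_3}$ with its coefficients frozen at $b$. For every open $U\subset Z_0$ and every sequence $e'_l\to e_3$, lower semicontinuity gives
\begin{equation}\label{lsc}
\int_{U\setminus\Lambda}X^0(\nabla v)\le\liminf_l\frac1{\delta_l}\int_UX_{e'_l}(u_l).
\end{equation}
Take $e_l'=e_3$. By \eqref{squares}, the functions $\p_3v$ and $Lv$ belong to $L^2(Z_0\setminus\Lambda)$, where $L$ is a first-order operator in $x'$ with constant complex coefficients. The operator $L$ is elliptic, because $D$ vanishes on gradients of rank one. Since $v\in L^2$, we have $s^{-1}\int_{\{\dist(\cdot,\Lambda)<s\}}|v|\to0$ as $s\to0$. A cut-off argument then shows that these functions are the distributional derivatives $\p_3v$ and $Lv$ in all of $Z_0$. Hence $v\in H^1_{\rm loc}(Z_0)$.

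\smallskip
\emph{Step 2. Strong convergence in $L^2(B_{1/4})$.} If the line is not present, this follows from Step 1. Suppose that it is present. By \eqref{slice}, for large $l$, Lemma \ref{L24} applies after rescaling to $m_{l,z}$ on $B'_{1/30}(a)$, whenever $\delta_l(z)$ is below a fixed constant. For small $s$ we deduce that
\[
\int_{B'_s(a)}|m_{l,z}-b_l|^2\le Cs\,\delta_l(z).
\]
Indeed, this is trivial if $\delta_l(z)\ge s$. Otherwise $\|\tilde m-b_l\|_{L^4}^2\le C\delta_l(z)$ near $a$ by Sobolev's inequality, and the disc where $\tilde m\ne m_{l,z}$ has area at most $C\delta_l(z)^4$. Integrating in $z$, we see that $|v_l|^2$ does not concentrate on $\Lambda$. So $v_l\to v$ in $L^2(B_{1/4})$.

\smallskip
\emph{Step 3. The boundary of a cylinder.} We use $Z=B'_R\times(-h,h)$ with $h\in(\frac34,\frac45)$. We take $R\in(\frac38,\frac25)$ if the line is present, and $R\in(\frac14,\frac3{10})$ if it is not. By Fatou's lemma we can choose $R$, $h$, a constant $K_1$ and a subsequence such that $\delta_l(\pm h)\le K_1\delta_l$, and $v_l$ is bounded in $H^1$ on the lateral face of $Z$.

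If the line is not present, put $\varphi_l=u_l|_{\p Z}$ and $e'_l=e_3$. If it is present, let $\varphi_l$ be obtained from $u_l|_{\p Z}$ by applying Lemma \ref{L24} on both flat faces. Then $\varphi_l=u_l$ outside two discs of radius $\lambda_l=O(\delta_l^2)$, with centres $P_{l,\pm}=(c_{l,\pm},\pm h)$. In this case put $e'_l=\pi(P_{l,+}-P_{l,-})$.

To locate the centres, fix $\chi\in C_c^1(B'_{1/2})$ with $\chi=1$ on $B'_{2/5}$. Lemma \ref{L24} and \eqref{off} give
\[
\int x'\chi\,J(m_{l,\pm h})\,dx'=4\pi c_{l,\pm}+O(\delta_l).
\]
So $c_{l,\pm}\to a$ by \eqref{flux}. By \eqref{div} and \eqref{Dprime}, the two integrals differ by at most $C\sqrt{\delta_l}$. Thus, for large $l$,
\begin{equation}\label{tilt}
|e'_l-e_3|\le C\sqrt{\delta_l},
\end{equation}
where $C$ does not depend on $K_1$.

In both cases $\psi_l=(\varphi_l-b_l)/\sqrt{\delta_l}$ is bounded in $H^1(\p Z)$. Its weak limit $\psi$ agrees with the trace of $v$ away from $\Lambda$, and so it is that trace.

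\smallskip
\emph{Step 4. Comparison.} Let $\zeta\in C_c^\infty(Z;T_bS^2)$. By \eqref{H}, for large $l$ we may define
\[
\tilde u_l=\pi\big(H\varphi_l+\sqrt{\delta_l}\,\zeta\big)=\pi\big(b_l+\sqrt{\delta_l}\,(H\psi_l+\zeta)\big).
\]
Since $H$ is compact, $\nabla\tilde u_l/\sqrt{\delta_l}\to\nabla(H\psi+\zeta)$ strongly in $L^2(Z)$.

If the line is not present, $\tilde u_l$ is a competitor for $u_l$. If it is present, Lemma \ref{L32} turns $\tilde u_l$ into a competitor, with $K$ bounded by \eqref{slice}. The two error terms in that lemma are $o(\delta_l)$. For the first this holds because $\lambda_l=O(\delta_l^2)$, and for the second because of the strong convergence. As $u_l$ is $\delta_l^2$-minimizing, we obtain
\[
\limsup_l\frac1{\delta_l}\int_ZX_{e'_l}(u_l)\le\int_ZX^0\big(\nabla(H\psi+\zeta)\big).
\]

Now $v-H\psi\in H^1_0(Z;T_bS^2)$. Comparing with \eqref{lsc}, we draw two conclusions. First, $v$ minimizes $\int_ZX^0$ among $T_bS^2$-valued maps with its boundary values. Secondly, the total masses converge, and \eqref{lsc} then gives
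\begin{equation}\label{nodefect}
\delta_l^{-1}X_{e'_l}(u_l)\,dx\wk X^0(\nabla v)\,dx\quad\text{in }Z .
\end{equation}

\smallskip
\emph{Step 5. Conclusion.} The forms $X^0$ and $W(b,\cdot)$ differ by a null Lagrangian. So $v$ solves a strongly elliptic system with constant coefficients, and $|v|+|\nabla v|\le C$ in $B_{1/5}$. Put $b'_l=\pi(b_l+\sqrt{\delta_l}\,v(y))$. By \eqref{nodefect} and Step 2,
\[
\limsup_l\delta_l^{-1}\,\Ex(u_l;B_\theta(y_l),e'_l,b'_l)\le C\theta^2 .
\]
Here $C$ depends only on the Frank constants, and we fix $\theta$ with $C\theta\le\frac12$. Finally, $C_1$ is given by \eqref{tilt} and the bound on $|v(y)|$.
\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}

Let $(u_j)$ be as in \eqref{limit}. Suppose that, for all large $j$, the map $u_j$ rescaled from $B_r(x_0)$ has excess at most $\delta$ and satisfies (a) or (b) of Proposition \ref{P}. Take $\delta\le\delta_1(\alpha/2)$ so small that $C_1\sum_{i\ge0}(\theta^i\delta)^{1/2}\le\alpha/2$. In case (a) we may take $\alpha=1$.

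Fix $y\in B_{r/8}(x_0)$ and put $r_i=\theta^ir$. We apply Proposition \ref{P} once in $B_r(x_0)$, and then repeatedly in the balls $B_{r_i}(y)$. The $i$th application needs $\tau_j/r_i\le(\theta^i\delta)^2$, which holds for large $j$. The choice of $\delta$ keeps $|b+e|\ge\alpha/2$ throughout in case (b). So for each $i\ge1$ and all large $j$ there are unit vectors $e_{i,j}$, $b_{i,j}$ with
\begin{equation}\label{iter}
\Ex(u_j;B_{r_i}(y),e_{i,j},b_{i,j})\le\theta^i\delta,\qquad E(u_j;B_{r_i}(y))\le3\Gamma r_i .
\end{equation}
From step $i$ to step $i+1$ these vectors change by at most $C_1(\theta^i\delta)^{1/2}$. After passing to a subsequence, they converge as $j\to\infty$ to vectors $e_i$, $b_i$, and
\[
\int_{B_{r_i}(y)}|u-b_i|^2\le\theta^i\delta\,r_i^3 .
\]
By Campanato's criterion,
\begin{equation}\label{holder}
u\in C^{1/2}(B_{r/8}(x_0)),\qquad|u-b|\le C\sqrt\delta\quad\text{in }B_{r/8}(x_0).
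\end{equation}
If the initial vector $b$ depends on $j$, then $b$ in \eqref{holder} denotes its limit.

In local coordinates on $S^2$, the Oseen--Frank system is strongly elliptic with quadratic growth. We use the classical fact that its continuous weak solutions are smooth; see \cite{Gi}.

\begin{proof}[Proof of Theorem \ref{T1}]
We claim that there is $\varepsilon_0>0$ such that, if $B_r(x_0)\Subset\Omega$ and $\mu(\overline{B_r(x_0)})\le\varepsilon_0r$, then $u$ is a smooth solution and $\nu=0$ in $B_{r/20}(x_0)$.

By Poincar\'e's inequality, the excess of $u_j$ is at most $C\varepsilon_0$ for a suitable $b$ and any $e$. So case (a) applies, and \eqref{holder} holds with $\delta=C\varepsilon_0$. By Fatou's lemma there is a cylinder $Z$, with $B_{r/20}(x_0)\subset Z\Subset B_{r/8}(x_0)$, such that $\int_{\p Z}|\nabla u_j|^2\le C\varepsilon_0$ along a subsequence. Then $u_j\wk u$ in $H^1(\p Z)$.

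Let $H$ be the extension operator of Section 3, rescaled to $Z$. For small $\varepsilon_0$, \eqref{H} and \eqref{holder} allow us to define
\[
\hat u_j=\pi(Hu_j+u-Hu).
\]
These maps are continuous, agree with $u_j$ on $\p Z$, and converge to $u$ in $H^1(Z)$. Hence
\[
\mu(Z)\le\liminf_jE(u_j;Z)\le E(u;Z).
\]
So $\nu(Z)=0$, and $u_j\to u$ in $H^1_{\rm loc}(Z)$. For $V\in C_c^\infty(Z;\R^3)$ and small $t$, we can now pass to the limit in $E(u_j)\le E(\pi(u_j+tV))+\tau_j$. Thus $u$ is a weak solution in $Z$, and the claim follows.

Define
\begin{equation}\label{Sigma}
\Sigma=\{x\in\Omega:\mu(\overline{B_r(x)})>\varepsilon_0r\text{ for all }r<\dist(x,\p\Omega)\}.
\end{equation}
By the claim, $\Sigma$ is relatively closed, and outside $\Sigma$ the map $u$ is a smooth solution and $\nu=0$. Vitali's covering lemma gives $\Ha^1(\Sigma)\le C\mu(\Omega)/\varepsilon_0$. So $\Sigma$ has zero capacity. Multiplying test functions by bounded cut-offs which vanish near $\Sigma$ and tend to $1$ in $H^1$, we see that $u$ is a weak solution in $\Omega$.
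\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $B=B_{r/8}(x_0)$. Case (b) gives \eqref{iter} and \eqref{holder}. By Theorem \ref{T1}, $u$ is a continuous weak solution in $B$, so it is smooth there. It remains to identify $\nu$.

Consider the stress tensors $T_j=T(u_j)$, where
\[
T_{il}(u)=W\delta_{il}-\p_iu\cdot\frac{\p W}{\p(\p_lu)} .
\]
Along a subsequence, $T_j\,dx$ converges to a matrix measure $\mathcal T$. For $Y\in C_c^\infty(\Omega;\R^3)$,
\[
E(u_j\circ(\mathrm{id}+tY))=E(u_j)-t\int T_j:\nabla Y+O(t^2),
\]
uniformly in $j$. Since $\tau_j\to0$, it follows that $\dv\mathcal T=0$. Outside $\Sigma$ we have $u_j\to u$ in $H^1_{\rm loc}$. Hence $\mathcal T=T(u)\,dx+\mathcal T^s$, where $\mathcal T^s$ is carried by $\Sigma$ and $|\mathcal T^s|\le C\nu$. In $B$ the map $u$ is a smooth solution, so $\dv T(u)=0$ and $\dv\mathcal T^s=0$.

The stress tensor of the Lagrangian $\xi_e\cdot D$ is $\xi_e\otimes D$, by direct computation. Since $X_e$ is a non-negative quadratic form, for every $e$ we have
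\begin{equation}\label{stress}
|T_j-\xi_e(u_j)\otimes D(u_j)|\le CX_e(u_j)^{1/2}|\nabla u_j| .
\end{equation}

Fix $y\in\Sigma\cap B$ and put $e(y)=\lim_ie_i$. Choose $j(i)\to\infty$ fast enough, and rescale $u_{j(i)}$ from $B_{r_i}(y)$ to $B_1$. By \eqref{iter} and \eqref{Xb}, these maps satisfy the hypotheses of Lemma \ref{L31}, after a rotation taking $e(y)$ to $e_3$. By \eqref{Sigma}, the limit energy measure has the origin in its support, so $\beta=\delta_0$.

The smooth parts of $\mu$ and $\mathcal T$ vanish under this rescaling. Lemma \ref{L31} and \eqref{stress} therefore show that, in $B_{1/2}$, the rescalings of $\nu$ and $\mathcal T^s$ converge respectively to
\[
\Gamma\,\Ha^1\llcorner\R e(y)\qquad\text{and}\qquad\Gamma\,e(y)\otimes e(y)\,\Ha^1\llcorner\R e(y).
\]
As the radii $r_i$ form a geometric sequence, $\nu(B_s(y))/(2s)\to\Gamma$ as $s\to0$, for every $y\in\Sigma\cap B$. By differentiation of measures, $\mathcal T^s=e(y)\otimes e(y)\,\nu$ in $B$.

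Thus $\Gamma^{-1}\nu$, with the directions $e(y)$, is a stationary one-dimensional varifold in $B$. It has density one at every point of its support $\Sigma\cap B$. By Allard's theorem \cite{Al}, such a varifold is a smooth embedded minimal submanifold with multiplicity one. So $\nu=\Gamma\Ha^1\llcorner\Sigma$ in $B$, and $\Sigma$ is locally a straight line there.
\end{proof}

\section{Existence of singular lines}

\begin{proof}[Proof of Theorem \ref{T3}]
Choose coordinates in which $I=\{0\}\times(-\ell,\ell)$. For small $\rho$, the component $U$ of $\Omega\cap\{|x'|<\rho\}$ containing $I$ is the region between two smooth graphs over $B'_\rho$. Fix any $b\in S^2\setminus\{-e_3\}$. For large $l$, use \eqref{trunc} to define
\[
u^l(x)=\omega_{1/l,b}(x')\ \text{ in }U,\qquad u^l=b\ \text{ in }\overline\Omega\setminus U.
\]
On the two graphs $u^l$ is defined by continuity. Let $g_l=u^l|_{\p\Omega}$. Then
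\begin{equation}\label{upper}
\int_\Omega X_{e_3}(u^l)\le\frac Cl,\qquad E(u^l;\Omega)\le2\ell\Gamma+\frac Cl,\qquad\int_{\p\Omega}|g_l-b|^2\le\frac Cl .
\end{equation}
From now on, constants may also depend on $\Omega$, $I$ and $\sigma$.

Every $g$ which is $C^1$-close to $g_l$ has an extension in $\A_g$ which is $C^1$-close to $u^l$. Let $\mathcal U_l$ be a $C^1$-open neighbourhood of $g_l$, so small that two conditions hold for all $g\in\mathcal U_l$. First, \eqref{upper} holds for $g$ and such an extension, with a larger $C$. Secondly, on the lower graph, parametrized by $x'$, the functions $G(g)J(g)$ and $G(g_l)J(g_l)$ differ by at most $1/l$ in $L^1$.

We show that (ii) holds on $\mathcal U_l$ for large $l$. For each $l$, take any $g\in\mathcal U_l$ and any minimizing sequence $(u_j)$ in $\A_g$ satisfying \eqref{limit}. Denote the limits by $u_{*,l}$, $\mu_l$, $\nu_l$, and the singular set by $\Sigma_l$.

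The difference between $E$ and $\int X_{e_3}$ is constant on $\A_g$. So, for large $j$,
\begin{equation}\label{small}
\int_\Omega X_{e_3}(u_j)\le\frac Cl,\qquad E(u_j;\Omega)\le2\ell\Gamma+\frac Cl,\qquad\int_\Omega|u_j-b|^2\le\frac Cl .
\end{equation}
The last bound follows from the first, by \eqref{Xb} and integration along vertical segments up to $\p\Omega$.

Let $z$ range over a compact subset of $(-\ell,\ell)$, and let $\chi\ge0$ be a $C^1$ function of $x'$ with sufficiently small support. Apply \eqref{div}, with $h=G$, in the part of $U$ below height $z$. By \eqref{Dprime} and \eqref{small},
\[
\int\chi\,G(u_j)D_3(u_j)(x',z)\,dx'=\int\chi\,G(g)J(g)\,dx'+O(l^{-1/2})=\Gamma\chi(0)+o(1)
\]
as $l\to\infty$. Also $W\ge GD_3-C(|D_1|+|D_2|)$. So every weak limit of $\mu_l$ is at least $\Gamma\Ha^1\llcorner I$. By \eqref{small}, its total mass is at most $2\ell\Gamma$. Hence
\begin{equation}\label{mul}
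\mu_l\wk\Gamma\,\Ha^1\llcorner I\quad\text{in }\Omega .
\end{equation}

Put $r=\sigma/4$, and cover $\overline{\Omega_{\sigma/2}}$ by finitely many balls $B_{r/8}(x_i)$ centred in this set. By \eqref{small} and \eqref{mul}, for large $l$ Theorem \ref{T2} applies in every $B_r(x_i)$, with $e=e_3$, $\alpha=|b+e_3|$ and $\delta=C/l$. So in a fixed neighbourhood of $\overline{\Omega_{\sigma/2}}$ the map $u_{*,l}$ is smooth and within $Cl^{-1/2}$ of $b$. In the same neighbourhood $\nu_l=\Gamma\Ha^1\llcorner\Sigma_l$, and $\Sigma_l$ is locally a straight line.

Test the Oseen--Frank system with $\varphi^2(u_{*,l}-b)$, where $\varphi$ is a cut-off function. Since $|u_{*,l}-b|$ is small, this gives $E(u_{*,l};\Omega_{\sigma/2})\le C/l$. Therefore \eqref{mul} becomes
\begin{equation}\label{length}
\Ha^1\llcorner\Sigma_l\wk\Ha^1\llcorner I\quad\text{in }\Omega_{\sigma/2}.
\end{equation}

Each component of $\Sigma_l\cap\Omega_{\sigma/2}$ is a straight segment with both ends on $\p\Omega_{\sigma/2}$. By \eqref{Sigma} and \eqref{mul}, these segments lie in a neighbourhood of $I$ which shrinks to $I$ as $l\to\infty$. For small $\sigma$, the chord $I$ crosses each of $\p\Omega_{\sigma/2}$ and $\p\Omega_\sigma$ exactly twice, and it does so transversally. A component with both ends near the same crossing point is short, and misses $\Omega_\sigma$. Every other component is close to $I\cap\Omega_{\sigma/2}$, and by \eqref{length} there is exactly one of them for large $l$. The data and the minimizing sequences were arbitrary, so (ii) holds with $\mathcal U=\mathcal U_l$ for all large $l$.

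Finally, every extension of $g$ in $H^1\cap C(\overline\Omega;S^2)$ is a strong $H^1$ limit of maps in $\A_g$. A minimizer in either class of (i) would thus give a minimizing limit with $\nu=0$, contrary to (ii). This proves (i). If $(u,\nu)$ is a minimizing limit and $u$ is continuous on $\overline\Omega$, then
\[
\inf_{\A_g}E\le E(u;\Omega)=\mu(\Omega)-\nu(\Omega)\le\inf_{\A_g}E-\Gamma\Ha^1(S),
\]
which is impossible. This proves (iii).
\end{proof}

\end{document}
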